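# Unknotting numbers from Hofer geometry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a new lower bound for the unknotting number $u$, and use it to show that $u$ is unbounded on knots of genus one. For odd $a,b>0$ and all odd $c$ with $|c|$ large, the pretzel knot $P(a,b,c)$ has unknotting number exactly $(a+b)/2$. The bound does not decrease under connected sum. In particular, $u(T\#J)>u(T)/8$ for every nontrivial torus knot $T$ and every knot $J$. The proofs rest on the fact that a crossing change acts on $SU(2)$ character varieties with small meridional holonomy by a Hamiltonian diffeomorphism of small Hofer norm.

## 1. Introduction

### Previous results

Most lower bounds for $u(K)$ cannot exceed twice the genus of $K$. This applies to all bounds coming from the slice genus or the Seifert form. Owens [Ow] passed this barrier using Heegaard Floer correction terms, proving that the genus one knot $9_{35}=P(3,3,3)$ has $u=3$. To my knowledge, no genus one knot was known to have $u\ge4$.

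Ito [It, Question 1] asks whether $u$ is unbounded on knots of any fixed genus. He records the conjecture that $u(P(a,b,c))=(a+b)/2$ for odd $3\le a\le b\le c$, and notes that even $u\ge 4$ for large $a,b,c$ was unknown.

Connected sums are also poorly understood. Composite knots have $u\geq 2$ [Sc], but $u$ is not additive [BH], and additivity fails for every nontrivial torus knot with a suitable partner [DKT]. It is open whether $u(K\#J)\ge u(K)$. For $2\le p<q$ one has $u(T_{p,q})=(p-1)(q-1)/2$ [KM]. The best bound I know for $u(T_{p,q}\#J)$ with arbitrary $J$ is $p-1$, from torsion in knot Floer homology [AE, JMZ]. It does not grow with $q$.

### New results

**Theorem A.** Let $a,b,c$ be odd integers.

1. For fixed $a,b>0$ and all sufficiently large $|c|$, we have $u(P(a,b,c))=(a+b)/2$.
2. There is an absolute constant $\kappa>0$ with the following property. If $|a|\le|b|\le|c|$, $|b|\ge3$ and $|a+b|\ge|b|/2$, then $u(P(a,b,c))\le |b|$ and
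$$u(P(a,b,c)\#J)\ge\kappa|b|\quad\text{for every knot }J.$$

These knots have genus one, so this answers Ito's question. It proves the pretzel conjecture exactly when $c$ is large, and up to a universal factor in all cases. Part 2 also applies to the genus one two-bridge knots ($a=\pm1$) and to the ribbon knots $P(n,n,-n)$.

Part 1 is a case of a general theorem.

**Theorem B.** Let $K_0$ be obtained from a two-component link $\mathcal L$ by attaching a band joining the components. Let $K_l$ be obtained by adding $l$ full twists to the band. For all sufficiently large $|l|$,
$$u(K_l\#J)\ge|\mathrm{lk}(\mathcal L)|\quad\text{for every knot }J.$$

**Theorem C.** For coprime $p,q\ge2$ and every knot $J$,
$$u(T_{p,q}\#J)\ \ge\ \frac{(pq-1)^2}{16pq}\ >\ \frac{u(T_{p,q})}{8}.$$

All three theorems come from the following invariants.

**Theorem D.** For each integer $m\ge3$ there is an invariant $\beta_m(K)\in[0,m/4]$ of oriented knots such that:

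1. $\beta_m$ vanishes on the unknot;
2. a crossing change alters $\beta_m$ by at most $1$;
3. $\beta_m(K\#J)=\max\{\beta_m(K),\beta_m(J)\}$.

Consequently $u(K\#J)\ge\beta_m(K)$ for all $K$, $J$ and $m$.

### Method and credit

Representations of a knot group in $SU(2)$ with meridional eigenvalues $e^{\pm i\theta}$ form a Lagrangian intersection. For $\theta=\pi/m$, bubbles have area at least $2\pi\theta$, whereas a crossing change has Hofer norm at most $4\theta^2$. For small $\theta$, Floer theory below the bubbling threshold can therefore detect many crossing changes.

The ingredients are due to others:

- twist flows (Goldman [Go]);
- Floer theory below the bubbling threshold (Chekanov [Ch]);
- boundary depth (Usher [Us]);
- Lagrangian correspondences for tangles (Wehrheim–Woodward [WW]);
- the Y-map (Lekili–Lipyanskiy [LL]).

The Chern–Simons filtration in instanton homology has been used to bound clasp numbers [DS] and to obstruct same-sign unknotting [IPT]. We use no gauge theory. We take as known the standard analysis of holomorphic strips and polygons in the absence of bubbling: transversality, compactness, gluing and the monotonicity lemma.

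## 2. Floer theory below the bubbling threshold

Fix $\hbar>0$.

### 2.1 Algebra

Let $R_\delta=\mathbb F_2[T^a:a\in\mathbb R_{\ge0}]/(T^\delta)$. Every nonzero element is a unit times a power of $T$. Hence ideals are totally ordered and matrices have Smith normal forms.

A *complex* is a finitely generated free $R_\hbar$-module $C$ with an endomorphism $\partial$ satisfying $\partial^2=0$. Write $E(a)$ for the rank two complex with $\partial e=T^af$ and $\partial f=0$.

**Lemma 2.1.** Let $T^{a_1},\dots,T^{a_n}$ be the Smith invariants of $\partial$ with exponent less than $\hbar/2$. Then, over $R_{\hbar/2}$,
$$C/T^{\hbar/2}\cong R_{\hbar/2}^{\,r}\oplus E(a_1)\oplus\dots\oplus E(a_n),$$
with zero differential on the first summand.

*Proof.* Choose bases $(e_j)$ and $(f_j)$ with $\partial e_j=T^{a_j}f_j$, where $a_j\ge\hbar/2$ for $j>n$. Write $f_i=\sum c_{ij}e_j$. The equation $\partial^2=0$ gives $c_{ij}T^{a_i+a_j}=0$, so $c_{ij}$ is a nonunit for $i,j\le n$.

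Thus, modulo the maximal ideal, $f_1,\dots,f_n$ lie in the span of the $e_j$ with $j>n$. We can therefore complete $e_1,f_1,\dots,e_n,f_n$ to a basis using some of those $e_j$. The differentials of these added elements, and of $f_1,\dots,f_n$, vanish modulo $T^{\hbar/2}$. ∎

Define the *depth* by
$$\operatorname{dep}(C)=\begin{cases}\hbar/2& r\ge2,\\ \max\{0,a_1,\dots,a_n\}& r\le1.\end{cases}$$
For $0<\delta\le\hbar/2$, say that $C$ *splits at* $\delta$ if the complex $C/T^\delta$ has a direct summand $R_\delta^2$ with zero differential. A complex of positive depth splits at its depth.

**Lemma 2.2.**

1. Suppose that $C$ splits at $\delta$, and that $f:C\to C'$ and $g:C'\to C$ are chain maps with $gf$ homotopic to $T^E$. Then $\delta\le\operatorname{dep}(C')+E$. In particular, $\delta\le \operatorname{dep}(C)$.
2. If $C$ and $C'$ have odd rank, then $\operatorname{dep}(C\otimes C')=\max\{\operatorname{dep}C,\operatorname{dep}C'\}$.

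*Proof.* (1) Put $D=\operatorname{dep}(C')$ and suppose $D+E<\delta$. By Lemma 2.1, $T^DH(C'/T^\delta)$ is cyclic. Its image under $g$ contains $T^{D+E}H(C/T^\delta)$, which contains a direct sum of two nonzero modules. This is impossible, since the submodules of a cyclic module are totally ordered.

(2) Both values of $r$ are odd, hence positive. Now use Lemma 2.1 and the isomorphism $E(a)\otimes E(a')\cong E(\min\{a,a'\})^{\oplus2}$. ∎

### 2.2 Lagrangian pairs

Call a closed symplectic manifold *admissible* if it is connected and simply connected and its periods lie in $\hbar\mathbb Z$. All Lagrangians in such a manifold will be closed, connected and simply connected.

Spheres and discs then have area in $\hbar\mathbb Z$. For a pair $L_0,L_1$ there is an action $\mathcal A:L_0\cap L_1\to\mathbb R/\hbar\mathbb Z$, unique up to a constant, such that every strip from $x$ to $y$ has area congruent to $\mathcal A(x)-\mathcal A(y)$.

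If $L_0$ moves by the flow of $H$, and $x_t,y_t$ are paths of intersection points, Stokes' theorem gives
$$\tfrac{d}{dt}\big(\mathcal A(x_t)-\mathcal A(y_t)\big)=\pm\big(H(x_t)-H(y_t)\big),\tag{1}$$
with a sign depending only on conventions.

For a transverse pair, let $C(L_0,L_1)$ be freely generated over $R_\hbar$ by $L_0\cap L_1$. Its differential counts rigid holomorphic strips of area less than $\hbar$, with weight $T^{\rm area}$. No bubbling occurs at these areas, so $\partial^2=0$. Write $\operatorname{dep}(L_0,L_1)$ for the depth. Exchanging the Lagrangians or negating the symplectic form transposes $\partial$, and so preserves depth.

**Lemma 2.3.** Depth is independent of the almost complex structure. If $\phi$ is generated by $H_t$ and $E=\int_0^1(\max H_t-\min H_t)\,dt$, then
$$|\operatorname{dep}(\phi L_0,L_1)-\operatorname{dep}(L_0,L_1)|\le E.$$

*Proof.* This is Chekanov's continuation argument. The energy of a continuation solution is at most its topological energy plus $\int\max H_t$ in one direction, and plus $-\int\min H_t$ in the other. Weight each solution by $T$ raised to this upper bound. In the homotopy for either composite, use the topological energy plus $E$.

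All exponents are nonnegative and additive under breaking. Only exponents below $\hbar$ contribute, and these exclude bubbling. We obtain chain maps whose composites are homotopic to $T^E$, and Lemma 2.2 applies. A change of almost complex structure is the case $E=0$. ∎

We extend depth to nontransverse pairs by continuity under small Hamiltonian perturbations. By Weinstein's neighbourhood theorem, depth is continuous under smooth convergence of our simply connected Lagrangians.

**Lemma 2.4.** Suppose that $L_0$ and $L_1$ intersect cleanly along a circle $Z$ which is an isolated component of $L_0\cap L_1$. Then $\operatorname{dep}(L_0,L_1)>0$. If all other intersection points have action at distance at least $\delta$ from $\mathcal A(Z)$, where $\delta\le\hbar/2$, then $\operatorname{dep}(L_0,L_1)\ge\delta$.

*Proof.* Take a sequence of perturbations tending to zero that make the pair transverse and replace $Z$ by two points. Fix a small isolating neighbourhood of $Z$. By the monotonicity lemma, there is $\delta_0>0$ such that any strip which has an end at one of the two points and leaves this neighbourhood has area at least $\delta_0$.

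A strip with both ends among the two points has area $o(1)$ or at least $\hbar-o(1)$. The small strips stay near $Z$, and their areas are determined by their endpoints. By Poźniak's theorem [Po], the local Floer homology is $H_*(Z;\mathbb F_2)$. This has rank two, so the small strips cancel.

The two points therefore span a summand with zero differential modulo $T^{\min\{\delta_0,\hbar/2\}}$. Under the action hypothesis, strips joining them to other generators have area at least $\delta-o(1)$, so the complex splits at $\delta-o(1)$. Apply Lemma 2.2. ∎

**Lemma 2.5 (reduction).** Let $P,Q$ be admissible, and let $A\subset P$, $B\subset Q$ and $\Lambda\subset P\times Q$ be Lagrangians. Suppose that $\Lambda$ is transverse to $A\times Q$, and that projection embeds $Z=\Lambda\cap(A\times Q)$ as a connected, simply connected Lagrangian $\Lambda_A\subset Q$. Then
$$\operatorname{dep}(A\times B,\Lambda)=\operatorname{dep}(B,\Lambda_A),$$
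and the two pairs have the same intersection number modulo two.

*Proof.* Perturb $B$ to be transverse to $\Lambda_A$. Both pairs are then transverse, and projection identifies their generators.

Consider holomorphic maps $v$ of area less than $\hbar$ from $(\mathbb R\times[0,1])\setminus\{(0,1)\}$ to $P\times Q$, with boundary conditions
$$v(s,0)\in A\times B,\qquad v(s,1)\in\Lambda\ \ (s<0),\qquad v(s,1)\in A\times\Lambda_A\ \ (s>0).$$
Use a generic domain-dependent almost complex structure. For $s\gg0$, take it to be a product whose $P$-factor is independent of the domain. At $+\infty$, the $P$-component has a removable singularity and the $Q$-component converges to a point of $B\cap\Lambda_A$. At $(0,1)$, allow any limit in the clean intersection $\Lambda\cap(A\times\Lambda_A)=Z$.

Nonconstant solutions are regular by genericity. There is one constant solution for each generator, and we check that it is regular of index zero.

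By Stokes' theorem, an element of the linearized kernel is constant. It lies in $T\Lambda\cap T(A\times B)=0$. For the index, observe that
$$T(A\times\Lambda_A)=TZ\oplus(TA\times0),$$
with the summands lying in the transverse subspaces $T\Lambda$ and $T(A\times B)$ respectively. The three linear boundary conditions thus split into planar triples, in each of which two lines coincide and the third is transverse to them. After deforming the complex structure to a split one, each summand is the operator of a constant strip between transverse lines. It has index zero, as required.

Spheres, discs and strips breaking off at $(0,1)$ all have area in $\hbar\mathbb Z$, the last because $Z$ is connected. They therefore do not occur. For the same reason, a strip breaking off at $+\infty$ has constant $P$-component.

Counting rigid solutions with weight $T^{\rm area}$ thus gives a chain map $C(A\times B,\Lambda)\to C(B,\Lambda_A)$. Modulo the maximal ideal it counts only constant solutions and is the identity matrix. Hence it is an isomorphism. ∎

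By linear symplectic algebra, the transversality hypothesis is equivalent to injectivity of $T\Lambda\cap T(A\times Q)\to TQ$. We will check it in this form.

## 3. The invariant

### 3.1 Moduli spaces

Identify $SU(2)$ with the unit quaternions, and define $|g|\in[0,\pi]$ by $\operatorname{Re}g=\cos|g|$. Then $|gg'|\le|g|+|g'|$, and $|g|^2$ is smooth away from $-1$. Put
$$\theta=\pi/m,\qquad \hbar=2\pi\theta,\qquad \mathcal C=\{g:|g|=\theta\}.$$
For odd $N\ge1$, let
$$M_N=\{(x_1,\dots,x_N,y,z)\in\mathcal C^{N+2}:x_1\cdots x_Nyz=1\}/SO(3).$$

No such tuple is abelian, because an odd multiple of $\theta$ is never in $2\pi\mathbb Z$. So the conjugation action is free and $M_N$ is a closed manifold of dimension $2N-2$. The space $M_1$ is a point. Each $M_N$ is a smooth projective moduli space of rank two parabolic bundles on $\mathbb P^1$ [MS], and is a rational variety [Ba, BY]. It is therefore connected and simply connected.

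Give $M_N$ the Atiyah–Bott–Goldman form $\omega$ for the inner product $-\operatorname{tr}(\xi\eta)$ on $\mathfrak{su}(2)$. We use the following standard facts [AMM, Go].

**(a)** The form $\omega$ is induced by $\sum_j\mathrm{pr}_j^*\omega_{\mathcal C}+\varpi$. Here $\omega_{\mathcal C}$ is $\frac12\sin2\theta$ times the area form of the unit sphere. The fusion form $\varpi$ is a smooth 2-form on $SU(2)^{N+2}$, independent of $\theta$, with
$$d\varpi=\sum_j\mathrm{pr}_j^*\chi-\mathrm{mult}^*\chi.$$
The Cartan form $\chi$ is twice the volume form of $S^3$. Its total integral is $4\pi^2$, and
$$\int_{\mathcal C}\omega_{\mathcal C}+\int_{|g|\le\theta}\chi=2\pi\sin2\theta+(4\pi\theta-2\pi\sin2\theta)=4\pi\theta.$$

**(b)** The braid generator $\sigma_j:(x_j,x_{j+1})\mapsto(x_jx_{j+1}x_j^{-1},x_j)$ is a symplectomorphism. Inserting an adjacent pair $(w,w^{-1})$, with $w\in\mathcal C$ arbitrary, defines a Lagrangian correspondence from $M_N$ to $M_{N+2}$. It is an $S^2$-bundle over $M_N$.

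**(c)** Let $g$ be a product of consecutive $x_j$, and suppose $g\ne-1$ everywhere. The time $t$ Hamiltonian flow of $|g|^2$ conjugates those entries by $g^t=\exp(t\log g)$ and fixes the others. This fixes our sign convention for flows.

**Lemma 3.1.** $M_N$ is admissible.

*Proof.* We have $H_2(M_N)=\pi_2(M_N)$ and $\pi_1SO(3)=\mathbb Z/2$. So twice any class lifts to a sphere $f=(f_j)$ of tuples with product $1$. Extend each $f_j$ to a map $F_j:B^3\to\{|g|\le\theta\}$. By (a), the area of $f$ is
$$4\pi\theta\sum_j\deg f_j-4\pi^2\deg\Big(\prod_jF_j\Big).$$
This lies in $4\pi\theta\mathbb Z$ because $\pi=m\theta$. ∎

### 3.2 Definition

Draw $K$ as a long knot, sliced into elementary crossings, cups and caps. Each level has an odd number $N$ of strands; assign $M_N$ to it. Assign the graph of $\sigma_j^{\pm1}$ to a crossing, the insertion correspondence to a cup, and its transpose to a cap.

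This gives spaces $W_0,\dots,W_n$, with $W_0=W_n=M_1$, and Lagrangians $\Lambda_j\subset W_{j-1}^-\times W_j$. In $\prod_{j=1}^{n-1}(W_j\times W_j^-)$, set
$$\boldsymbol\Lambda=\prod\Lambda_j,\qquad\boldsymbol\Delta=\prod\Delta_{W_j},\qquad\beta_m(K)=\frac{\operatorname{dep}(\boldsymbol\Lambda,\boldsymbol\Delta)}{4\theta^2}.$$

Fix a representative $(e^{\mathbf i\theta},y,z)$ of $W_0$. An intersection point then lifts uniquely to a Wirtinger labelling of the diagram. Thus $\boldsymbol\Lambda\cap\boldsymbol\Delta$ is the space of representations of the knot group sending a chosen meridian to $e^{\mathbf i\theta}$. Likewise, $T\boldsymbol\Lambda\cap T\boldsymbol\Delta$ is its Zariski tangent space.

Call a composition of consecutive correspondences *embedded* if the intermediate points are determined by the two end points, both as points and to first order. Lemma 2.5, with $A$ a product of diagonals, shows that performing such a composition preserves depth, provided the composite is connected and simply connected.

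If only two Lagrangians $L_0,L_1\subset M_N$ remain, the depth is $\operatorname{dep}(L_0,L_1)$. This is Lemma 2.5 with $\Lambda$ the diagonal.

### 3.3 Proof of Theorem D

Sliced diagrams of isotopic tangles are related by the following moves [Tu]: commuting distant pieces, cancelling a zigzag, the braid relations, absorbing a crossing of the two legs of a cup or cap, and sliding a strand across a cup or cap.

The two sides of each move have the same set-theoretic composite, as one sees from (b). For example, $\sigma_1(w,w^{-1})=(w^{-1},w)$ and
$$\sigma_2(w,w^{-1},x)=(w,w^{-1}xw,w^{-1})=\sigma_1^{-1}(x,w,w^{-1}).$$
The composites are graphs or iterated $S^2$-bundles over some $M_N$, so they are connected and simply connected. They are also embedded:

- Composition with a graph is always embedded.
- If an outer tuple is longer than the middle tuple, the middle tuple is obtained from it by deletion.
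- In a zigzag, the middle tuple is obtained by replacing an entry $w$ by $(w,w^{-1},w)$.
- For a cup followed by a disjoint cap, the uninvolved entries represent a point of some $M_N$ and have trivial stabilizer. They fix the relative conjugation of the outer tuples, which then determine the middle tuple.

Each argument also holds to first order. Hence $\beta_m$ and the mod two intersection number are knot invariants. For the unknot the complex is $R_\hbar$, which proves (1). The bound $\beta_m\le m/4$ follows from $\operatorname{dep}\le\hbar/2$.

The map $\sigma_j^2$ conjugates $x_j$ and $x_{j+1}$ by their product. By (c), it is the time one flow of
$$H=|x_jx_{j+1}|^2,\qquad 0\le H\le4\theta^2.$$
This function is smooth because $2\theta<\pi$. A crossing change therefore moves $\boldsymbol\Lambda$ by a Hamiltonian of oscillation at most $4\theta^2$, and Lemma 2.3 gives (2). It also follows that the mod two intersection number is $1$ for every knot.

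Stacking two long knots produces a level $M_1$, which is a point. The pair for $K\#J$ is thus the product of the pairs for $K$ and $J$. With a product almost complex structure, its complex is the tensor product. Lemma 2.2(2) gives (3). ∎

## 4. Torus knots: proof of Theorem C

Assume $p<q$ and take $m=\lceil pq/2\rceil$, so that $p\theta<\pi$. Since $J$ is arbitrary, we may use either mirror image of $T_{p,q}$.

For $(x_1,\dots,x_p)\in\mathcal C^p$, put $\Pi=x_1\cdots x_p$ and extend the sequence by $x_{j+p}=\Pi^{-1}x_j\Pi$. Applying $\sigma_1^{-1},\dots,\sigma_{p-1}^{-1}$ in that order gives the shift $\mathsf s:(x_j)\mapsto(x_{j+1})$.

Present the knot as the closure of $\mathsf s^q$ with the first strand left open. The intersection points are the fixed tuples of $\mathsf s^q$ with $x_1=e^{\mathbf i\theta}$. The only abelian one is the constant tuple.

**The nonabelian points.** A fixed tuple satisfies $x_{j+q}=x_j$. Since $p$ and $q$ are coprime, there is a power $\gamma$ of $\Pi$ with $x_{j+1}=\gamma x_j\gamma^{-1}$. The elements $\gamma^q$ and $(x_1\gamma)^p=\Pi\gamma^p$ commute with every $x_j$.

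For a nonabelian tuple these two elements equal $\pm1$. Hence
$$|x_1\gamma|=\pi r/p,\qquad|\gamma|=\pi r'/q,\qquad 0<r<p,\quad0<r'<q.$$
The strict triangle inequality gives $|r'p-rq|<pq/m\le2$. Replacing $\gamma$ by $-\gamma$ if necessary, we get $r'p-rq=1$, which determines $r$ and $r'$.

With $x_1$ fixed, prescribing $\operatorname{Re}\gamma$ and $\operatorname{Re}(x_1\gamma)$ cuts out a circle of noncommuting elements $\gamma$ transversely. The relations $\gamma^q=\pm1$ and $(x_1\gamma)^p=\pm1$ persist to first order, by irreducibility, and they fix both real parts to first order. So the nonabelian points, which we construct next, form one clean circle $Z$.

**The action.** For $m/p\le s\le q$, choose $\gamma_s$ continuously with
$$|x_1\gamma_s|=\frac{\pi r}{p},\qquad|\gamma_s|=\frac{\pi r}{p}+\frac{\pi}{ps}.$$
Since $\theta<\pi/p$, the spherical triangle with these two sides and third side $\theta$ exists. It is nondegenerate for $s>m/p$, and there we take $\gamma_s$ smooth. At $s=m/p$, the element $\gamma_s$ commutes with $x_1$.

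Put $x_j=\gamma_s^{j-1}x_1\gamma_s^{1-j}$, and let $\nu$ be the unit axis of $\gamma_s$. Then
$$\Pi=(x_1\gamma_s)^p\gamma_s^{-p}=e^{-\pi\nu/s},\qquad\gamma_s^q=\pm\Pi^{-t},\qquad\text{where } t=\frac{q-s}{p}.$$
The tuple is therefore fixed by $\phi_t\circ\mathsf s^q$, where $\phi_t$ is the flow of $H=|\Pi|^2$. At $s=q$ it lies in $Z$, and at $s=m/p$ it is the constant tuple.

Along this path $H=\pi^2/s^2$. The constant tuple is fixed for all $t$ and has $H=p^2\theta^2$. By (1), the action difference at $t=0$ is, up to sign,
$$\frac1p\int_{m/p}^q\Big(p^2\theta^2-\frac{\pi^2}{s^2}\Big)ds=\theta^2\,\frac{(pq-m)^2}{pq}.$$
This is at most $m\theta^2/2$, which is less than $\hbar/2$. Lemma 2.4 gives
$$\beta_m(T_{p,q})\ge\frac{(pq-m)^2}{4pq}\ge\frac{(pq-1)^2}{16pq}>\frac{(p-1)(q-1)}{16}.$$
Theorem D completes the proof. ∎

## 5. Twisting a band

### 5.1 The limit $\theta\to0$

Write each entry of a tuple as $\exp(\theta X_j)$ with $X_j\in S^2$. The equation $\theta^{-1}\log\prod\exp(\theta X_j)=0$ extends smoothly to $\theta=0$, where it reads $\sum X_j=0$. This equation is regular, since an odd number of unit vectors with sum zero cannot be collinear.

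By (a), the form $\omega/\theta$ also extends smoothly, because $\varpi$ contributes $O(\theta^2)$ to $\omega$. Thus, for fixed $N$, the spaces $(M_N,\omega/\theta)$ form a smooth family for small real $\theta\ge0$. At $\theta=0$ we obtain the space of equilateral polygons in $\mathbb R^3$.

The elementary correspondences extend as well. At $\theta=0$, a crossing transposes two vectors and a cup inserts $(X,-X)$. The function
$$F_j=\theta^{-2}|x_jx_{j+1}|^2$$
extends smoothly, with limit $|X_j+X_{j+1}|^2$. With respect to $\omega/\theta$,
$$\sigma_j^{2k}\ \text{ is the time } k\theta \text{ flow of } F_j.\tag{2}$$

### 5.2 A calculation in $T^*S^2$

We use a theorem of Milinković and Oh [MO]. Let $S$ be a Lagrangian Hamiltonian isotopic to the zero section of the cotangent bundle of a closed manifold, with a generating function $G$ quadratic at infinity. Then the filtered Floer homology of $S$ with the fibre over a point agrees, up to normalization, with the sublevel homology of $G$ over that point.

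A class that is born and later dies, a *finite bar* of length $a$, corresponds to a summand $E(a)$ of the area-weighted Floer complex.

**Lemma 5.1.** Let $\lambda,\tau>0$, and let $V(w)=\pm2\lambda\,w\cdot\mathbf i$ on the unit sphere. Let $S\subset T^*S^2$ be the image of the graph of $dV$ under the time one flow of $\pm\tau|\xi|^2$. Then $(S,T^*_{\mathbf i}S^2)$ has a finite bar of length at least $4\lambda-\pi^2/\tau$, if this number is positive.

*Proof.* Applying $\xi\mapsto-\xi$ if necessary, assume that the flow is the forward geodesic flow. We use a broken geodesic generating function.

For $v\in T_wS^2$, let $R(v)$ be the rotation with rotation vector $w\times v$. An $n$-tuple $v_1,\dots,v_n\in T_wS^2$ defines a broken geodesic from $w$, with vertices $w_j=R(v_1)\cdots R(v_j)w$ and segment lengths $|v_j|$. Set
$$G(w;v)=\frac n{4\tau}\sum_j|v_j|^2+V(w_n).$$

The derivative of $w_n$ in each $v_j$ has norm at most one. So at a fibre-critical point, $|v_j|\le2\tau\max|dV|/n$. Take $n$ even and large enough that this is less than $\pi$. The vertices are then local coordinates, and the first variation formula shows that $G$ generates $S$.

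Cutting off $V(w_n)$ at large $|v|$, and adding a positive quadratic form on a complementary bundle, makes $G$ quadratic at infinity. Neither operation affects its sublevel homology.

Now fix $w=\mathbf i$, and let $w_+\in\{\pm\mathbf i\}$ be the maximum point of $V$. Consider the circle of broken geodesics that go from $\mathbf i$ to $w_+$ along a fixed minimal path, and then to $-w_+$ along a variable meridian. Use $n/2$ equal steps for each part. On this circle,
$$G\le\min V+\pi^2/\tau.$$

The sublevel set $\{G<\max V\}$ maps to the space of paths from $\mathbf i$ that end in $S^2\setminus\{w_+\}$. This path space is homotopy equivalent to $\Omega S^2$. Our circle maps to the generator of $H_1(\Omega S^2;\mathbb F_2)$, because the meridians sweep out $S^2$ once. Its class therefore survives at all levels below $\max V$. It eventually dies, since the domain is a vector space. Finally, $\max V-\min V=4\lambda$. ∎

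### 5.3 The twisting estimate

Let $\mathcal T_0$ be the tangle from one strand to three consisting of a cup in positions $1,2$ and a straight strand. Fix any sliced diagram of $\mathcal T_0$, and mark $r$ places where two strands are adjacent.

For $k\in\mathbb Z^r$, insert $k_j$ full twists at the $j$th place to obtain $\mathcal T_k$. Let $\lambda(k)$ be the linking number of its two arcs, and put $\|k\|=\sum|k_j|$. Let $K(k,l)$ be the long knot consisting of $\mathcal T_k$, then $\sigma_1^{2l}$, then a cap in positions $2,3$.

**Proposition 5.2.** Consider a sequence of triples $(k,l,m)$ with $k\neq0$ and
$$\|k\|\theta\to0,\qquad\|k\|\,|l|\,\theta^2\to\tau\in(0,\infty),\qquad|\lambda(k)|/\|k\|\to\lambda.$$
Then
$$\liminf\frac{\beta_m(K(k,l))}{\|k\|}\ge\lambda-\frac{\pi^2}{4\tau}.$$

*Proof.* We may assume that the right side is positive. Passing to subsequences, assume also that $k/\|k\|$ converges and that $l$ has constant sign.

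*Step 1: coordinates.* In $M_3$, the spheres $L=\{x_1x_2=1\}$ and $L'=\{x_2x_3=1\}$ meet transversely in one point, including at $\theta=0$. Parametrize $L$ by $w=X_1$, with $X_3=\mathbf i$ and $y,z$ fixed. Choose Weinstein charts for $(L,\omega/\theta)$, smooth in $\theta$, in which $L'$ is the fibre over $\mathbf i$.

The function $F_1$ has a Morse–Bott minimum of value zero along $L$. Its quadratic part therefore defines a metric on $L$, depending smoothly on $\theta$. At $\theta=0$ this is the unit round metric. Indeed, near $L$ the flow of $F_1$ rotates $X_1$ at angular speed $2\sqrt{F_1}$ about an axis almost perpendicular to $X_1$, and it fixes the last three vectors.

*Step 2: the Lagrangian of the tangle.* Using (2), replace the twists at the marked places by flows for real times $t=(t_1,\dots,t_r)$. The tangle $\mathcal T_k$ corresponds to $t=k\theta$.

At $(\theta,t)=(0,0)$, a labelling assigns $\pm w$ along one arc and $\pm\mathbf i$ along the other, with signs given by the direction of the strand. All labels are determined by $w$, also to first order. So the total composition is embedded.

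Embeddedness is an open condition. For small $(\theta,t)$, the composite is therefore the graph of a 1-form $\alpha(\theta,t)$ on $L$, smooth in all variables. We have $\alpha(\theta,0)=0$, because the diagram then represents $\mathcal T_0$.

When a Lagrangian moves by a Hamiltonian flow, its reduction moves to first order by the differential of the Hamiltonian restricted to the set $Z$ of Lemma 2.5. Here the Hamiltonian at the $j$th place is $|X+X'|^2$, where $X,X'$ label the two strands. It is constant if the strands belong to the same arc. Otherwise it is $2+2\epsilon_j\,w\cdot\mathbf i$, where $\epsilon_j=1$ for parallel strands and $\epsilon_j=-1$ for antiparallel strands.

Up to an overall sign, $\epsilon_j$ is also the change in linking number caused by a full twist at that place. Hence, with $\varepsilon=\|k\|\theta$,
$$\varepsilon^{-1}\alpha(\theta,k\theta)\longrightarrow dV\ \text{ in }C^\infty,\qquad V=\pm2\lambda\,w\cdot\mathbf i.$$

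*Step 3: rescaling.* Write the fibre coordinate as $\varepsilon\xi$, and use the form $\omega/(\|k\|\theta^2)$, which is canonical in $(w,\xi)$. The charts now exhaust $T^*S^2$, and the bubbling threshold becomes $2\pi/\varepsilon\to\infty$.

The map $\sigma_1^{2l}$ is generated by
$$\frac{l}{\|k\|}F_1(w,\varepsilon\xi),$$
which converges smoothly on compact sets to $\pm\tau|\xi|^2$. So the image of the tangle's Lagrangian converges smoothly to the sphere $S$ of Lemma 5.1. By Lemma 2.3, we may replace it by a fixed small perturbation of $S$ transverse to the fibre, at an arbitrarily small cost in depth.

Fix a regular almost complex structure on $T^*S^2$ that is standard at infinity. By the monotonicity lemma, strips of area at most $4\lambda$ cannot leave a certain fixed disc bundle. This remains true in $M_3$ once the chart contains a larger disc bundle and we extend the almost complex structure from there.

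The complexes in $M_3$ and in $T^*S^2$ therefore agree modulo $T^{4\lambda}$. By Lemmas 5.1 and 2.2, the lower limit of the rescaled depth is at least $4\lambda-\pi^2/\tau$. The rescaled depth equals $4\beta_m(K(k,l))/\|k\|$. ∎

### 5.4 Proof of Theorem B

Assume $\mathrm{lk}(\mathcal L)\ne0$. Cut the knot open just above the twist box of the band. The complementary tangle has the same endpoint matching as $\mathcal T_0$, so it is obtained from a diagram of $\mathcal T_0$ by crossing changes.

Thus $K_l=K(k,\pm l)$ for a fixed $k$ with $|\lambda(k)|=|\mathrm{lk}(\mathcal L)|$. Take $m=\lfloor\sqrt{|l|}\rfloor$, so that $\tau=\pi^2\|k\|$. Proposition 5.2 gives
$$\liminf_{|l|\to\infty}\beta_m(K_l)\ge|\mathrm{lk}(\mathcal L)|-\tfrac14.$$
Now apply Theorem D and the integrality of $u$. ∎

## 6. Pretzel knots: proof of Theorem A

At most $(|a|+|b|)/2$ crossing changes turn $(a,b)$ into $\pm(1,-1)$, which gives the unknot. This proves both upper bounds.

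Cutting the third band of $P(a,b,c)$ leaves the boundary of an annulus with $a+b$ half twists. Its components have linking number $\pm(a+b)/2$. So part 1 follows from Theorem B.

The knots in part 2 are nontrivial, so $u(P(a,b,c)\#J)\ge1$ handles bounded $|b|$. It remains to exclude a sequence satisfying the hypotheses with
$$|b|\to\infty,\qquad\sup_m\beta_m(P(a,b,c))/|b|\to0.\tag{3}$$
After passing to a subsequence, one of two cases holds.

### Case 1: $|c|/|b|\to\infty$

Write $(a,b,c)=(2k_1+1,\,2k_2-1,\,2l+1)$. Up to sign conventions, the knot is $K(k,l)$ for a fixed marked diagram. We have
$$|b|/4\le|\lambda(k)|\le\|k\|\le|b|+1.$$
Choose $m=\lfloor\sqrt{\|k\|\,|l|/2}\rfloor$. Along a subsequence, Proposition 5.2 applies with $\tau=2\pi^2$ and $\lambda\ge1/4$. It gives $\liminf\beta_m/|b|\ge1/32$, contradicting (3).

### Case 2: $(a,b,c)/|b|\to(e_1,e_2,e_3)$ with $e_2e_3\ne0$

Cut the outer bottom arc of the standard pretzel diagram. After composing correspondences, the knot is represented in $M_7$ by the pair $(\sigma_1^a\sigma_3^b\sigma_5^cL_0,\,L_1)$, where
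$$L_0=\{x_2x_3=x_4x_5=x_6x_7=1\},\qquad L_1=\{x_2x_3=x_4x_5=x_1x_6=1\}.$$

For a constant $s>0$ to be chosen, take $m$ with $|b|\theta\to s$. By (2), the pair converges smoothly to a pair in the polygon space at $\theta=0$. For $j=1,2,3$, the limiting braid rotates $X_{2j-1}$ and $X_{2j}$ about their sum $U_j$ through the angle $\pi+se_j|U_j|$.

**Claim.** For large $s$, the limiting pair has a clean circle of intersection.

An intersection point amounts to two triples of unit vectors $(A_j)$ and $(A_j')$, indexed modulo $3$, with $A_1=\mathbf i$. They are the values of $X_{2j-1}$ before and after the braid. The conditions are that
$$A_j-A_{j+1}=A'_j-A'_{j+1}=U_j,$$
and that $A'_j$ is obtained from $A_j$ by the stated rotation.

Work where the $A_j$ are linearly independent. They are the vertices of a triangle with sides $d_j=|U_j|$, opposite angles $\alpha_j$ and circumradius $\rho<1$. The $d_j$ are local coordinates on the space of such triples modulo rotation about $\mathbf i$.

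Let $O$ be the circumcentre of the triangle. The unit spheres centred at the $A_j$ meet transversely at $0$ and $2O$. So the difference equations have exactly two solutions, both nondegenerate: $A'_j=A_j$ and $A'_j=A_j-2O$. We use the second.

Projecting perpendicularly to $U_j$ shows that the angle from $A_j$ to $A'_j$ about $U_j$ is $\pi+\psi_j(d)$, where
$$\psi_j=\pm2\arctan\frac{\rho\cos\alpha_j}{\sqrt{1-\rho^2}}.$$
Thus any regular solution of
$$se_jd_j-\psi_j(d)\in2\pi\mathbb Z\qquad(j=1,2,3)\tag{4}$$
gives a clean circle.

Suppose $e_1\ne0$. On a small ball of triangles, the maps $d\mapsto(e_jd_j-\psi_j/s)_j$ converge in $C^1$ to a diffeomorphism as $s\to\infty$. For large $s$ they are local diffeomorphisms whose images contain a fixed ball. That ball contains a point of $(2\pi/s)\mathbb Z^3$, giving a regular solution of (4).

Suppose $e_1=0$. Work near a right triangle with hypotenuse $d_1$, where $\psi_1=0$ and $\partial\psi_1/\partial d_1\ne0$. The same argument applies to
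$$d\mapsto(\psi_1,\ e_2d_2-\psi_2/s,\ e_3d_3-\psi_3/s),$$
with target set $\{0\}\times(2\pi/s)\mathbb Z^2$. This proves the claim.

Fix such an $s$. The classes $[\omega/\theta]$ have periods in $2\pi\mathbb Z$ and converge, so they are eventually constant. The limiting space is therefore admissible with $\hbar=2\pi$. By Lemma 2.4, the limiting pair has depth $D>0$.

Moser's theorem identifies $(M_7,\omega/\theta)$ with the limiting space by symplectomorphisms converging to the identity. By continuity, the depths with respect to $\omega/\theta$ converge to $D$. Hence
$$\frac{\beta_m(P(a,b,c))}{|b|}=\frac{D+o(1)}{4\theta|b|}\longrightarrow\frac{D}{4s}>0.$$
This contradicts (3) and completes the proof. ∎

The constant $\kappa$ and the thresholds in Theorems A and B come from compactness arguments and are not explicit. The exact pretzel conjecture for comparable $a,b,c$ remains open.
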